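# Quantization of Poisson actions and Poisson homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every proper Poisson action of a connected Poisson Lie group can be quantized: the manifold carries a star product which is a module algebra over the Etingof–Kazhdan quantum group. The Lie bialgebra and the Poisson structure are arbitrary. The same holds for Poisson actions of reductive groups on smooth affine varieties. Consequently every Poisson homogeneous space with compact stabilizer, or with reductive stabilizer in the algebraic case, can be quantized. So can every quasi-Poisson manifold of a compact connected group.

## 1. Introduction

### 1.1 The problem

Drinfeld [Dr] classified Poisson homogeneous spaces by Lagrangian subalgebras of the double. Lu [Lu] explained this classification through a Lie algebroid attached to any Poisson action, and Meinrenken [Me] extended both results to Dirac actions. Poisson actions arose as classical limits of quantum group actions. The question behind the classical theory is whether they really are such limits.

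We treat two settings together.

- **Smooth.** $M$ is a manifold, $\mathbb F=\mathbb R$ or $\mathbb C$, and $\mathcal O=C^\infty(M,\mathbb F)$. Lie algebras and tensors have coefficients in $\mathbb F$.
- **Algebraic.** $M$ is a smooth affine variety over $\mathbb F=\mathbb C$ with coordinate ring $\mathcal O$. Groups are affine algebraic, and all data are algebraic.

Let $(\mathfrak g,\delta)$ be a finite-dimensional Lie bialgebra, and write $x\wedge y=x\otimes y-y\otimes x$. A *Poisson action* of $\mathfrak g$ on $(M,\pi)$ is a Lie algebra morphism $\rho:\mathfrak g\to\operatorname{Vect}(M)$ such that
$$[\rho(x),\pi]=\rho(\delta x).$$
A right Poisson action of a Poisson Lie group $G$ gives such a $\rho$. We let $\gamma:G\to\Lambda^2\mathfrak g$ be the right-trivialized Poisson tensor of $G$. It is a 1-cocycle with derivative $\delta$. The group is *coboundary* if $\gamma(g)=\operatorname{Ad}_g r-r$ for some $r\in\Lambda^2\mathfrak g$.

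Let $U_\hbar(\mathfrak g)$ be the Etingof–Kazhdan quantization of $\mathfrak g$ for a fixed Drinfeld associator.

**Definition.** A *quantization* of the action consists of the following data.

- A unital bidifferential star product on $\mathcal O[[\hbar]]$ with $f\star g-g\star f=\hbar\{f,g\}+O(\hbar^2)$.
- An algebra morphism $\rho_\hbar:U_\hbar(\mathfrak g)\to\operatorname{Diff}(M)[[\hbar]]$, equal to $\rho$ modulo $\hbar$, such that
$$\rho_\hbar(u)(f\star g)=\sum\rho_\hbar(u_{(1)})f\star\rho_\hbar(u_{(2)})g,\qquad \rho_\hbar(u)1=\varepsilon(u).\tag{1}$$

### 1.2 Results

Throughout, $G$ is connected.

**Theorem A.** *A Poisson action of a Poisson Lie group $G$ on $M$ has a quantization in each of the following cases.*

1. *The action is proper; for example, $G$ is compact.*
2. *$G$ is coboundary and preserves an affine connection on $M$.*
3. *The differentiable cohomology $H^2(G,C^\infty(M))$ vanishes.*
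4. *In the algebraic setting, $G$ is reductive.*

*A Poisson action of a Lie bialgebra with $H^2(\mathfrak g,\mathcal O)=0$ also has a quantization, whether or not it integrates to a group action.*

**Theorem B.** *Every Poisson homogeneous space $H\backslash G$ with $H$ compact has a quantization. In the algebraic setting the same holds for $H$ reductive. If $G$ is coboundary, it suffices that $\mathfrak h$ have an $H$-invariant complement in $\mathfrak g$.*

For the next statement, let $t\in(S^2\mathfrak g_{\mathbb C})^G$, and let
$$\Phi=1+\tfrac{\hbar^2}{24}[t_{12},t_{23}]+\cdots$$
be the corresponding associator. A *quasi-Poisson structure* [AKM] on a $G$-manifold is an invariant bivector whose bracket satisfies
$$\{\{f,g\},h\}+\text{cyclic}=\tfrac14\,\rho([t_{12},t_{23}])(f,g,h).$$

**Theorem C.** *Let $G$ be compact. Every quasi-Poisson $G$-manifold has a $G$-invariant bidifferential deformation $m$ of the product on $C^\infty(M,\mathbb C)[[\hbar]]$, with commutator $\hbar\{\cdot,\cdot\}+O(\hbar^2)$, such that*
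$$m(m\otimes1)=m(1\otimes m)\Phi.$$

This applies in particular to the function algebras of all quasi-Hamiltonian $G$-spaces, which are the Hamiltonian spaces of the Cartan–Dirac structure.

All three theorems follow from the next one. Recall that $H^\bullet(\mathfrak g,K;\mathcal O)$ is the cohomology of $\operatorname{Hom}_K(\Lambda^\bullet(\mathfrak g/\mathfrak k),\mathcal O)$.

**Theorem D.** *Consider a Poisson action of $G$ and a closed subgroup $K\subset G$, or a Poisson action of $\mathfrak g$ and $K=\{1\}$. Assume:*

- *(i) $K$ preserves an affine connection on $M$.*
- *(ii) The submodule $\mathcal O\otimes\mathfrak k\subset\mathcal O\otimes\mathfrak g$ has a $K$-stable complementary $\mathcal O$-submodule, and there is $r\in\mathcal O\otimes\Lambda^2\mathfrak g$ with $k\cdot r=r+\gamma(k)$ for all $k\in K$.*
- *(iii) $H^2(\mathfrak g,K;\mathcal O)=0$.*

*Then the action has a quantization. It can be chosen so that every $k\in K$ with $\gamma(k)=0$ preserves $\star$ and satisfies $k\rho_\hbar(u)k^{-1}=\rho_\hbar(\operatorname{Ad}_ku)$.*

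We do not classify quantizations, and we do not decide whether actions outside these hypotheses can always be quantized. For $\delta=0$, there are counterexamples if one also requires the action to stay undeformed [Tg].

### 1.3 Previously known results

Kontsevich [Ko] settled the case of trivial $G$, and Etingof and Kazhdan [EK1, EK2] quantized Lie bialgebras. The main existence results for actions were the following.

- For $\delta=0$ and an invariant connection, Dolgushev [Do] constructed invariant star products. Esposito, Nest, Schnitzer and Tsygan [ENST] added momentum maps.
- Esposito and de Kleijn [EdK] treated triangular Lie bialgebras.
- Halbout quantized twists of Lie bialgebras [Ha2]. He also quantized quasi-Poisson principal bundles in the coboundary case, allowing the Lie algebra to be deformed [Ha3]. This addressed a conjecture of Enriquez and Etingof on free actions [EE1].
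- Li-Bland and Ševera [LS] quantized Poisson structures induced by actions of the double with coisotropic stabilizers.
- Homogeneous spaces were quantized in the split case [EK3] and in families arising from dynamical twists; see [EE3, KMST].

Poisson actions can also be viewed as 1-shifted coisotropic structures [Sa]. Pridham [Pr] quantized such structures as curved $A_\infty$-algebras acted on by $E_2$-algebras; see also [AM]. That output is weaker than an associative star product with a Hopf algebra action, and the curvature is the obstacle we have to remove.

To my knowledge, Theorems A–C are new even for compact simple groups.

### 1.4 Method

A Poisson action does not preserve $\pi$. As in [Lu, Me], we pass to a larger object on which $G$ acts by automorphisms with inner generators. Here it is a Gerstenhaber algebra $A\subset\Lambda\mathfrak g\otimes\mathbb F[p]$, and the action is a morphism from $A$ to multivector fields with $p\mapsto\pi$.

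Tamarkin's formality theorem gives a $G_\infty$-morphism from $A$ to a resolution of the Hochschild complex (§3). The main step deforms it so that it takes values in operators with at least one argument (§4). A degree argument then yields a strict morphism of Lie bialgebras. The Etingof–Kazhdan functor turns this morphism into a module algebra (§5).

The use of that functor to compare $U_\hbar(\mathfrak g)$ with a brace algebra follows Tamarkin and Halbout [Ta, Ha2]. Our adapted morphisms are a variant of those in [ENST].

## 2. Algebraic tools

### 2.1 $G_\infty$-algebras

We follow [CV, §§3–6]. Gradings are shifted so that brackets have degree $0$ and products have degree $1$.

Let $T^n$ be the space of $(n+1)$-vector fields on $M$, and $D^n$ the space of polydifferential operators with $n+1$ arguments. Thus $T^{-1}=D^{-1}=\mathcal O$. The Hochschild–Kostant–Rosenberg map $\operatorname{hkr}:T\to D$ sends $\pi$ to $\frac12\{\cdot,\cdot\}$.

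For a graded space $V$, let $T^c(V)$ be the tensor coalgebra. Let $L(V)$ be its augmentation ideal modulo shuffles. With the cobracket $\Delta-\Delta^{\rm op}$, this is the cofree conilpotent Lie coalgebra on $V$. Put
$$B(V)=S(L(V)[1]).$$
It has a cocommutative coproduct and a cobracket extending that of $L(V)$. The words *morphism* and *coderivation* will refer to both structures. The *arity* of a monomial is its number of letters from $V$, and $\operatorname{pr}$ is the projection to arity one.

By cofreeness, morphisms $F:B(V')\to B(V)$ with $F(1)=1$ correspond to their *corestrictions* $\alpha=\operatorname{pr}F$. We write $\alpha_n$ for the restriction to arity $n$. Likewise, coderivations along $F$ correspond to their corestrictions.

Every $G_\infty$-structure used below is a dg Lie bialgebra structure on $L(V)$ with the given cobracket. Its Chevalley–Eilenberg differential on $B(V)$ is denoted by $b$, and $b_n$ is the arity $n$ part of $\operatorname{pr}b$. For a closed element $v\in V^0$, multiplication by $v$ is a coderivation of $B(V)$, and
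$$[b,\,v\,\cdot\,]=\operatorname{ad}v.\tag{2}$$

A *$G_\infty$-morphism* is a morphism $F$ commuting with $b$. In particular it is an $L_\infty$-morphism $L(V')\to L(V)$ whose linear term preserves cobrackets.

If $V$ is a Gerstenhaber algebra, then $L(V)$ has the Harrison differential, and its bracket satisfies $\operatorname{pr}[a,a']=[\operatorname{pr}a,\operatorname{pr}a']$.

For a Maurer–Cartan element $\omega\in V^1$, the twist $V^\omega$ is obtained by adding $\operatorname{ad}\omega$ to the differential of $L(V)$. A $G_\infty$-morphism sends $\omega$ to the Maurer–Cartan element $\alpha(e^\omega)$. It induces a $G_\infty$-morphism between the twists, with corestriction $c\mapsto\alpha(e^\omega c)$ in positive arity [CV, §6.2]. In our applications these series terminate or converge $\hbar$-adically.

### 2.2 The Etingof–Kazhdan functor

**Theorem 2.1** ([EK1, EK2, EE2]; the dg version is in the appendix of [GH]). *Let $\mathfrak l$ be a topologically free dg Lie bialgebra over $\mathbb F[[\hbar]]$ with cobracket divisible by $\hbar$. The $\hbar$-adic completion of $S(\mathfrak l)$ is a dg Hopf algebra $Q(\mathfrak l)$. Its product and coproduct are universal series of compositions of brackets, cobrackets and permutations. The terms without cobrackets give $U(\mathfrak l)$. With $Q(f)=S(f)$, the functor $Q$ is an equivalence onto the category of dg quantized enveloping algebras.*

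By definition, $U_\hbar(\mathfrak g)=Q(\mathfrak g[[\hbar]],\hbar\delta)$.

The same series terminate for a Lie bialgebra of the form $L(V)$, and so define $Q(L(V))$ over $\mathbb F$. Indeed, give arity $n$ the weight $n-1$. Brackets do not raise total weight, and cobrackets lower it.

We need the fact that $Q$ preserves inner derivations.

**Lemma 2.2.** *Let $x\in\mathfrak l$ be homogeneous with $\delta x=0$, where $\mathfrak l$ is either $L(V)$ or $(\mathfrak l_0[[\hbar]],\hbar\delta)$ for a graded Lie bialgebra $\mathfrak l_0$. Then $x$ is primitive in $Q(\mathfrak l)$. The graded commutator with $x$ in $Q(\mathfrak l)$ equals the extension $S(\operatorname{ad}x)$ of $\operatorname{ad}x$ to a derivation of $S(\mathfrak l)$.*

*Proof.* The second case, read coefficient by coefficient in $\hbar$, implies the first. So take $x\in\mathfrak p=\ker\delta\subset\mathfrak l_0$. This is a Lie subbialgebra whose quantization is $U(\mathfrak p)[[\hbar]]$. Hence $x$ is primitive.

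The map $\operatorname{ad}x$ is a derivation of the Lie bialgebra $\mathfrak l_0$. Therefore
$$N(x)=S(\operatorname{ad}x)-[x,\cdot]$$
is a derivation of $Q(\mathfrak l)$. It vanishes modulo $\hbar$. It also vanishes on $\mathfrak p$, so it commutes with $[z,\cdot]$ for $z\in\mathfrak p$. It follows that
$$N([z,y])=[N(z),N(y)]\qquad(z,y\in\mathfrak p).\tag{3}$$

Suppose that $N(x)\equiv0\pmod{\hbar^m}$ for all pairs $(\mathfrak l_0,x)$, where $m\ge1$. Freely adjoin generators to the Lie algebra $\mathfrak l_0$ to form $\mathfrak l_0\langle x'\rangle$ and $\mathfrak l_0\langle z,y\rangle$, with $|z|=0$ and $|x'|=|y|=|x|$. Extend $\delta$ as a cocycle vanishing on the new generators. The co-Jacobi identity holds on generators, so both are Lie bialgebras.

The morphism $\mathfrak l_0\langle x'\rangle\to\mathfrak l_0\langle z,y\rangle$ with $x'\mapsto[z,y]$ is injective, as one sees from leading words in the enveloping algebras. By (3) and naturality, $N(x')\equiv0\pmod{\hbar^{2m}}$. The surjection $\mathfrak l_0\langle x'\rangle\to\mathfrak l_0$ with $x'\mapsto x$ gives the same congruence for $N(x)$. Iterating, we get $N=0$. ∎

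### 2.3 Tamarkin's theorems

A *$B_\infty$-algebra* is a graded space $V$ with a dg bialgebra structure on the coalgebra $T^c(V)$. For $V=D$, the product is given by braces:
$$\operatorname{pr}\big(P\cdot(P_1|\cdots|P_n)\big)=P\{P_1,\dots,P_n\}.$$
Here $P\{P_1,\dots,P_n\}$ is the signed sum of all order-preserving insertions of the $P_i$ into $P$. The corestriction of the product vanishes when the left factor has length at least two. The differential is the commutator with the pointwise product $\mu\in D^1$.

**Theorem 2.3** (Tamarkin [Ta]; see [TT, Hi, GH]). *For a $B_\infty$-algebra $V$, there is a dg Lie bialgebra structure on $L(V)$ and an isomorphism of dg Hopf algebras*
$$Q(L(V))\cong T^c(V).$$
*It is the identity on $V$, and on $L(V)$ it commutes with $\operatorname{pr}$. These data are universal expressions in the operations of $V$. The bracket and the isomorphism involve only the product of $T^c(V)$.*

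To recall the construction, filter $T^c(V)$ by giving a product of tensors of lengths $n_i\geq1$ the weight $\sum(n_i-1)$. The associated graded is generated by primitive elements, so the completed Rees algebra is a quantized enveloping algebra. One applies $Q^{-1}$ and uses the grading to set $\hbar=1$. The resulting Lie coalgebra is cofreely cogenerated by its projection to $V$.

We always give $B_\infty$-algebras this $G_\infty$-structure. Lemma 2.2 has two consequences.

- **(T1)** Twisting $L(V)$ by $\omega$ corresponds to adding $[\omega,\cdot]$ to the differential of $T^c(V)$.
- **(T2)** In an algebra of polydifferential operators, let $v$ be a vector field, possibly with differential forms as coefficients. Then $\operatorname{ad}v$ acts on $L(V)$ letter by letter. Indeed, $v\{P_1,\dots,P_n\}=0$ for $n\ge2$, so the commutator with $v$ acts on $T^c(V)$ letter by letter.

Let $\mathcal T$ and $\mathcal D$ be the analogues of $T$ and $D$ for the ring of formal power series in $\dim M$ variables.

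**Theorem 2.4** ([Ta]; [Ha1, Theorem 4.5]; [CV, §9 and Theorem A.1.1]). *There is a $G_\infty$-morphism $\mathcal T\to\mathcal D$ whose corestriction $\psi$ has the following properties.*

- *(F1) Its components are $GL$-equivariant polydifferential operators with constant coefficients, and $\psi_1=\operatorname{hkr}$.*
- *(F2) $\psi(v_1\cdots v_n)=0$ for vector fields $v_1,\dots,v_n$ and $n\ge2$.*
- *(F3) $\psi(v\cdot c)=0$ if $v$ is a linear vector field and $c$ has positive arity.*

## 3. The Gerstenhaber algebra of a Poisson action

### 3.1 The algebra $A$

Consider the free graded commutative algebra $\Lambda\mathfrak g\otimes\mathbb F[p]$, where $p$ has the degree of a bivector. Extend the bracket of $\mathfrak g$ by the Leibniz rule and
$$[x,p]=\delta x,\qquad[p,p]=0.$$
The Jacobi identities on generators are the Jacobi, cocycle and co-Jacobi identities of $\mathfrak g$. So this is a Gerstenhaber algebra.

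Let $A$ be its augmentation ideal, with our shifted grading. It is concentrated in degrees $\ge0$, and
$$A^0=\mathfrak g,\qquad A^1=\Lambda^2\mathfrak g\oplus\mathbb Fp.$$
A Poisson action is precisely a morphism of Gerstenhaber algebras $\rho:A\to T$, with $\rho(p)=\pi$.

The group $G$ acts on the commutative algebra $A$ by
$$g\cdot x=\operatorname{Ad}_gx,\qquad g\cdot p=p+\gamma(g).$$
The derivative of this action is $x\mapsto[x,\cdot]$. Since $G$ is connected, it preserves the bracket, and $\rho$ is $G$-equivariant.

Put $C=B(A)$, with arity components $C_n$. Since $A$ has only binary operations, $b$ maps $C_n$ to $C_{n-1}$. For $\xi\in\mathfrak k$, let $I_\xi$ be multiplication by $\xi$ on $C$. By (2),
$$[b,I_\xi]=\mathcal L_\xi,\tag{4}$$
where $\mathcal L_\xi$ denotes the derivative of the $K$-action.

### 3.2 An adapted formality morphism

**Proposition 3.1.** *Assume (i). There is a $B_\infty$-algebra $V$ with a $K$-action, containing $D$ as a $K$-stable subalgebra, with the following properties.*

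*(a) $V$ is a $K$-equivariant $\mathcal O$-module. It has anticommuting $\mathcal O$-linear operators $\iota_\xi$ of degree $-1$, which depend linearly and equivariantly on $\xi\in\mathfrak k$ and vanish on $D$. Extend them letter by letter to $B(V)$. Then $I_\xi=\rho(\xi)\cdot{}+\iota_\xi$ satisfies (4) on $B(V)$.*

*(b) As a complex of $K$-modules, $V=D\oplus Z$, where $Z$ has a $K$-equivariant contracting homotopy.*

*(c) There is a $K$-equivariant $G_\infty$-morphism $F:C\to B(V)$ commuting with all $I_\xi$. Its corestriction satisfies $\alpha_1\equiv\operatorname{hkr}\circ\rho$ modulo $Z$.*

We call a $K$-equivariant morphism commuting with all $I_\xi$ *adapted*. Both $FI_\xi$ and $I_\xi F$ are coderivations along $F$. So they agree if and only if
$$\alpha(\xi)=\rho(\xi),\qquad\alpha(\xi\cdot c)=\iota_\xi\alpha(c)\quad\text{for }c\text{ of positive arity}.\tag{5}$$

*Proof.* We use the Fedosov resolution, as in [Do]; compare [CV, §10]. Symmetrize the invariant connection, and let $P\to M$ be the frame bundle. The formal exponential map attaches formal coordinates to each frame. Taylor expansion in these coordinates gives $K$-equivariant maps
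$$\tau:T\to\Omega^0(P;\mathcal T),\qquad\tau:D\to\Omega^0(P;\mathcal D).$$

There is a unique 1-form $\varpi$ on $P$, with values in formal vector fields, such that $\nabla=d+[\varpi,\cdot]$ annihilates all Taylor expansions. It satisfies the Maurer–Cartan equation and is $K$-invariant and $GL$-equivariant. Its values on vertical vectors are linear vector fields.

Let $V$ be the subalgebra of $GL$-basic forms in $\Omega(P;\mathcal D)^\varpi$. By (T1) and (T2), this twist changes only the unary operation, on both the $B_\infty$ and the $G_\infty$ side. The unary operation becomes $\nabla+d_H$, where $d_H$ is the Hochschild differential. We embed $D$ in $V$ by $\tau$.

(a) Let $\mathcal O$ act by multiplying forms, and let $\iota_\xi$ be contraction with the generating vector field $\xi_P$ on $P$. Only (4) needs proof. For a local function $f$ on $M$, equivariance of $\tau$ gives $\mathcal L_\xi\tau(f)=\tau(\rho\xi)\tau(f)$. On the other hand, $\nabla\tau(f)=0$ gives $\mathcal L_\xi\tau(f)=-\varpi(\xi_P)\tau(f)$. Hence
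$$\varpi(\xi_P)=-\tau(\rho\xi).\tag{6}$$

Contraction is a derivation of all operations of arity at least two. Thus $[b,\iota_\xi]$ is the letter by letter extension of
$$[\nabla+d_H,\iota_\xi]=\mathcal L_\xi-[\tau(\rho\xi),\cdot].$$
Together with (2) and (T2), this gives (4).

(b) Define $\sigma:V\to D$ to be zero on forms of positive degree, and on 0-forms put
$$\sigma(v)(f_0,\dots,f_n)=v(\tau f_0,\dots,\tau f_n)\big|_{\text{origin}}.$$
This is an equivariant chain map with $\sigma\tau=1$. Let $Z=\ker\sigma\cong V/D$.

The Fedosov complex has a homotopy $h$ which lowers form degree by one and satisfies $[\nabla,h]=1-\tau\sigma$ (see [Do]). It is constructed from the connection and the fibrewise Poincaré homotopy, so it is $K$-equivariant. On $V/D$ we have
$$[\nabla+d_H,h]=1+[d_H,h].$$
The last term lowers form degree and is therefore nilpotent. So $h(1+[d_H,h])^{-1}$ is an equivariant contraction.

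(c) Extend $\psi$ linearly over forms on $P$. By (F1) and (F2) it sends the Maurer–Cartan element $\varpi$ to $\varpi$. Twist by $\varpi$, and precompose with $\tau\rho$. This gives a $K$-equivariant $G_\infty$-morphism with corestriction
$$\alpha(c)=\psi\big(e^\varpi\cdot\tau\rho(c)\big)$$
in positive arity. The sum is finite because form degrees are bounded. Its values are $GL$-equivariant by (F1) and horizontal by (F3), so they lie in $V$. The 0-form part of $\alpha_1$ is $\tau\circ\operatorname{hkr}\circ\rho$. Hence $\sigma\alpha_1=\operatorname{hkr}\circ\rho$.

By (F2), $\alpha(\xi)=\rho(\xi)$. Contraction anticommutes with suspension, so by (6) it sends the factor $\varpi$ in $e^\varpi$ to $\tau(\rho\xi)$. It annihilates $\tau\rho(c)$. The Leibniz rule now gives
$$\iota_\xi\alpha(c)=\psi\big(e^\varpi\cdot\tau\rho(\xi\cdot c)\big)=\alpha(\xi\cdot c).$$
This proves (5). ∎

## 4. Removing the curvature

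Let $W=D^{\ge0}$ be the space of operators with at least one argument. It is a $B_\infty$-subalgebra of $D$. The Hochschild differential vanishes on $\mathcal O$, so we have a decomposition of complexes of $K$-modules
$$V=W\oplus\mathcal O\oplus Z.\tag{7}$$
Superscripts $W$, $\mathcal O$ and $Z$ will denote components in this decomposition.

**Proposition 4.1.** *Assume (i)–(iii). There is an adapted $G_\infty$-morphism $B(A)\to B(W)$ with $\alpha_1=\operatorname{hkr}\circ\rho$.*

The proof uses two lemmas.

### 4.1 The obstruction complex

The dg Lie algebra $L(A)$ acts on $\mathcal O$ through its projection to $A^0=\mathfrak g$. Let
$$\mathcal K=\operatorname{Hom}_K(C/\mathfrak kC,\mathcal O)$$
be its Chevalley–Eilenberg complex relative to $K$, with differential $\partial$. A $q$-cochain is a map defined on the part of $C$ of degree $-q$. The differential raises both $q$ and the arity by one.

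**Lemma 4.2.** *Under (ii) and (iii), every 2-cocycle of arity $n$ in $\mathcal K$ is the differential of a 1-cochain of arity $n-1$.*

*Proof.* Let $\mathfrak a=A/(A\cdot A)=\mathfrak g\oplus\mathbb Fp$. In this graded Lie algebra, $p$ is central and $K$-invariant. The projection $L(A)\to\mathfrak a$ is an equivariant morphism of dg Lie algebras. We claim that it induces a quasi-isomorphism of relative complexes.

By (ii), the submodule
$$E=(\mathcal O\otimes\mathfrak g)\oplus\mathcal O\,(p-r)\subset\mathcal O\otimes A$$
is $K$-stable. It freely generates $\mathcal O\otimes A$ as a nonunital graded commutative $\mathcal O$-algebra.

The Harrison complex of a free algebra is the direct sum of its generators and a complex with a natural contraction. This is the Koszul property of the commutative operad in characteristic zero [LV, Chapter 13]. Hence, as a complex of equivariant $\mathcal O$-modules, $\mathcal O\otimes L(A)$ is the sum of $E\cong\mathcal O\otimes\mathfrak a$ and a contractible complex. Since $\mathcal O\otimes\mathfrak k\subset E$, each map
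$$\mathcal O\otimes S^s\big((L(A)/\mathfrak k)[1]\big)\longrightarrow\mathcal O\otimes S^s\big((\mathfrak a/\mathfrak k)[1]\big)$$
is an equivariant $\mathcal O$-linear homotopy equivalence. It remains a homotopy equivalence after taking equivariant $\mathcal O$-linear maps to $\mathcal O$.

Filter the relative complexes by $s$. We have just proved the claim on associated graded complexes. Each relative complex is a product of subcomplexes on which arity minus cochain degree is constant. On these the filtration is finite in each degree. The claim follows.

The element $p$ has degree zero in $\mathfrak a[1]$. So the relative complex of $\mathfrak a$ is a product of copies of $C^\bullet(\mathfrak g,K;\mathcal O)$, one for each power of $p$. By (iii), $H^2(\mathcal K)=0$. Since $\partial$ raises arity by exactly one, the lemma follows. ∎

### 4.2 Deforming an adapted morphism

Let $F:C\to B(V)$ have corestriction $\alpha$, and let $\beta:C_n\to V[1]$ be homogeneous. On $C_{n+1}$, the arity two part of the coderivation along $F$ with corestriction $\beta$ depends only on $\alpha_1$ and $\beta$. Write $b_2(\alpha_1,\beta)$ for its image under $b_2$, and put
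$$\mathfrak d\beta=b_2(\alpha_1,\beta)-(-1)^{|\beta|}\beta b\ :\ C_{n+1}\to V[1].$$

**Lemma 4.3.** *Let $F$ be an adapted $G_\infty$-morphism. Let $\theta:C\to V[1]$ be a $K$-equivariant map of degree $-1$ which vanishes in arities less than $m$, where $m\ge1$. Suppose that*
$$\theta(\xi\cdot c)=-\iota_\xi\theta(c)\qquad(\xi\in\mathfrak k,\ c\in C).\tag{8}$$
*Then there is an adapted $G_\infty$-morphism whose corestriction $\alpha'$ satisfies*
$$\alpha'_j=\alpha_j\quad(j<m),\qquad\alpha'_m=\alpha_m+b_1\theta_m.$$
*If $\theta=\theta_m$ and $b_1\theta_m=0$, then also $\alpha'_{m+1}=\alpha_{m+1}+\mathfrak d\theta_m$.*

*Proof.* Consider the differential equation
$$\tfrac{d}{dt}\alpha^t=\operatorname{pr}(b\Theta^t+\Theta^tb),\qquad\alpha^0=\alpha.$$
Here $F^t$ is the morphism with corestriction $\alpha^t$, and $\Theta^t$ is the coderivation along $F^t$ with corestriction $\theta$.

In arity $n$, the right side involves $\alpha^t$ only in arities less than $n$. So there is a unique solution. It is polynomial in $t$ in each arity, and it is $K$-equivariant. Let $\alpha'$ be its value at $t=1$. The stated formulas follow by reading the equation in arities at most $m+1$.

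It remains to prove $[X,F^t]=0$ for $X=b$ and $X=I_\xi$. The failure of $[X,\Theta^t]$ to be a coderivation along $F^t$ consists of terms $\Theta^t\otimes[X,F^t]$ and $[X,F^t]\otimes\Theta^t$. Since $\Theta^t(1)=0$, we obtain:

> If $[X,F^t]$ vanishes on $C_{<n}$, then $[X,\Theta^t]$ is a coderivation along $F^t$ on $C_{\le n}$. It is therefore determined there by its corestriction.

Take $X=b$, and assume inductively that $[b,F^t]=0$ on $C_{<n}$. The coderivations $\frac d{dt}F^t$ and $[b,\Theta^t]$ have the same corestriction, so they agree on $C_{\le n}$. On this subcomplex,
$$\tfrac d{dt}[b,F^t]=[b,[b,\Theta^t]]=0.$$
Since $[b,F^0]=0$, this completes the induction. It also shows that $\frac d{dt}F^t=[b,\Theta^t]$ on all of $C$.

Now take $X=I_\xi$, and assume that $[I_\xi,F^t]=0$ on $C_{<n}$. By (8), $[I_\xi,\Theta^t]$ has zero corestriction, so it vanishes on $C_{\le n}$. Using (4) and equivariance, we get on $C_{\le n}$
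$$\tfrac d{dt}[I_\xi,F^t]=[I_\xi,[b,\Theta^t]]=[\mathcal L_\xi,\Theta^t]-[b,[I_\xi,\Theta^t]]=0.$$
Since $[I_\xi,F^0]=0$, this completes the second induction. ∎

### 4.3 Proof of Proposition 4.1

Start with the morphism of Proposition 3.1. Let $n\ge1$, and suppose that $\alpha_1,\dots,\alpha_{n-1}$ take values in $W$. We modify $F$, keeping these components fixed, so that $\alpha_n$ also takes values in $W$.

The operators $\iota_\xi$ vanish on $W$, and $\rho(\xi)\in W$. So (5) shows that $\alpha_n^Z$ and $\alpha_n^{\mathcal O}$ vanish on $\mathfrak kC$.

**Step 1: removing $\alpha_n^Z$.** In arity $n$, the equation $\operatorname{pr}(bF-Fb)=0$ expresses $b_1\alpha_n$ through $\alpha_1,\dots,\alpha_{n-1}$. Hence $b_1\alpha_n$ takes values in $W$, and $b_1\alpha_n^Z=0$. The contraction of $Z$ gives an equivariant map $\theta_n:C_n\to Z[1]$, vanishing on $\mathfrak kC$, with
$$b_1\theta_n=-\alpha_n^Z.$$

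We extend $\theta_n$ to a map satisfying (8). The complement in (ii) gives a $K$-stable complement to $\mathcal O\otimes\mathfrak k$ in $\mathcal O\otimes L(A)$, graded by degree and arity. Thus
$$\mathcal O\otimes C=\Lambda\mathfrak k\otimes C',$$
where $C'$ is the symmetric algebra over $\mathcal O$ on the shifted complement. Extend $\theta_n$ linearly over $\mathcal O$, and put
$$\theta(\xi_1\cdots\xi_s\,c)=(-1)^s\iota_{\xi_1}\cdots\iota_{\xi_s}\theta_n(c)\qquad(c\in C'_n).$$
Set $\theta=0$ on $\Lambda\mathfrak k\otimes C'_j$ for $j\ne n$.

The restriction of $\theta$ to $C$ is equivariant and satisfies (8). It vanishes in arities less than $n$ and equals $\theta_n$ in arity $n$. Lemma 4.3 now removes $\alpha_n^Z$. It leaves $\alpha_n^W$, $\alpha_n^{\mathcal O}$ and all lower components unchanged.

**Step 2: removing $\alpha_n^{\mathcal O}$.** The summand $\mathcal O$ has degree $-2$ in $V[1]$, so $\alpha_n^{\mathcal O}$ is a 2-cochain in $\mathcal K$. For $n=1$ it vanishes, because $C_1=A[1]$ lies in degrees $\ge-1$. After Step 1 for $n=1$, we therefore have $\alpha_1=\operatorname{hkr}\circ\rho$.

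Let $n\ge2$. If $\beta$ takes values in $W$, so does $\mathfrak d\beta$. If $\beta\in\mathcal K$, then $\mathfrak d\beta$ takes values in $D$, and
$$(\mathfrak d\beta)^{\mathcal O}=\pm\partial\beta.\tag{9}$$
To see this, apply a binary operation to $\alpha_1(a)\in W$ and $f\in\mathcal O$. For degree reasons the result lies in $W$, unless the operation is the bracket and $a\in A^0=\mathfrak g$. In that case it is $\rho(a)f$. These terms, together with $\beta b$, are the terms of the Chevalley–Eilenberg differential.

In arity $n+1$, the equation $\operatorname{pr}(bF-Fb)=0$ has the form
$$b_1\alpha_{n+1}+\mathfrak d\alpha_n+R=0.$$
Here $R$ is built from $\alpha_1,\dots,\alpha_{n-1}$, so it takes values in $W$. By (7), the image of $b_1$ has no $\mathcal O$-component. Taking $\mathcal O$-components and using (9), we get $\partial\alpha_n^{\mathcal O}=0$.

By Lemma 4.2 there is a 1-cochain $\theta\in\mathcal K$ of arity $n-1$ with $(\mathfrak d\theta)^{\mathcal O}=-\alpha_n^{\mathcal O}$. Both sides of (8) vanish for this $\theta$, and $b_1\theta=0$. Apply Lemma 4.3 with $m=n-1$. The components of arity less than $n$ do not change, and the new component $\alpha_n+\mathfrak d\theta$ takes values in $W$.

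Each component is constant after finitely many steps. In each arity, the morphism equation and (5) involve finitely many components. So the limit is an adapted $G_\infty$-morphism with values in $B(W)$. ∎

## 5. Proof of Theorem D

Let $F$ be the morphism of Proposition 4.1, with corestriction $\alpha$.

**The star product.** Since $[p,p]=0$, the element $\hbar p$ is Maurer–Cartan. Its image
$$\omega=\alpha(e^{\hbar p})=\tfrac\hbar2\{\cdot,\cdot\}+O(\hbar^2)\in\hbar W^1[[\hbar]]$$
is a Maurer–Cartan element of the Hochschild complex. Thus $m=\mu+\omega$ is an associative product with the required commutator.

Twisting $F$ gives an $L_\infty$-morphism
$$L(A)[[\hbar]]^{\hbar p}\longrightarrow L(W)[[\hbar]]^{\omega}.$$
Its linear term $\phi$ is a morphism of dg Lie coalgebras. For cocycles $y,z$ of degree zero, the difference $\phi[y,z]-[\phi y,\phi z]$ is the differential of an element of degree $-1$. But $L(W)$ has no elements of negative degree. Hence **$\phi$ preserves brackets of degree zero cocycles.** This is the reason for passing from $D$ to $W$.

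**A morphism of Lie bialgebras.** The Lie coalgebra $(\mathfrak g[[\hbar]],\hbar\delta)$ is conilpotent modulo each power of $\hbar$. So there is a unique Lie coalgebra morphism $x\mapsto\hat x$ from it to $L(A)[[\hbar]]$ with $\operatorname{pr}\hat x=x$. Writing $\delta x=\sum x'\otimes x''$, we have
$$\hat x=x+\tfrac\hbar2\sum(x'|x'')+(\text{terms of arity}\ge3\text{, divisible by }\hbar^2).$$

The map $x\mapsto(d+\hbar\operatorname{ad}p)\hat x$ is a coderivation along this morphism. Its corestriction is
$$\tfrac\hbar2\sum x'\wedge x''+\hbar[p,x]=\hbar\,\delta x-\hbar\,\delta x=0.$$
Hence every $\hat x$ is a cocycle of degree zero.

Next put $R(x,y)=[\hat x,\hat y]-\widehat{[x,y]}$. Then $\operatorname{pr}R=0$. By the cocycle identities in the two Lie bialgebras, the cobracket of $R(x,y)$ is $\hbar$ times an expression linear in values of $R$. If $R\equiv0\pmod{\hbar^N}$, its values therefore have zero cobracket modulo $\hbar^{N+1}$. This gives $R\equiv\operatorname{pr}R=0\pmod{\hbar^{N+1}}$. By induction, $R=0$.

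We have shown that
$$j:(\mathfrak g[[\hbar]],\hbar\delta)\to L(W)[[\hbar]]^\omega,\qquad j(x)=\phi(\hat x),$$
is a morphism of dg Lie bialgebras, where the source has zero differential. Modulo $\hbar$ it equals $\rho$.

**The quantum group action.** Modulo each power of $\hbar$, the universal series defining $Q$ terminate on both sides, and $S(j)$ intertwines them term by term. By Theorem 2.3 we obtain a bialgebra morphism
$$\Xi:U_\hbar(\mathfrak g)\to T^c(W)[[\hbar]].$$
Its image lies in degree zero, which is $T^c(\operatorname{Diff}(M))[[\hbar]]$. The image is annihilated by the twisted differential. By (T1), that differential is $[\mu,\cdot]+[\omega,\cdot]$. Therefore
$$m\cdot\Xi(u)=\Xi(u)\cdot m.\tag{10}$$

Put $a=\operatorname{pr}\Xi$, and define
$$\rho_\hbar(u)=\varepsilon(u)\operatorname{id}+a(u).$$
Since $\Xi$ is a coalgebra morphism,
$$\Xi(u)=\varepsilon(u)+a(u)+\sum\big(a(u_{(1)})\,\big|\,a(u_{(2)})\big)+\cdots.$$

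An operator with one argument admits at most one insertion. Projecting $\Xi(uu')=\Xi(u)\Xi(u')$ therefore gives
$$a(uu')=\varepsilon(u)a(u')+a(u)\varepsilon(u')+a(u)\circ a(u').$$
So $\rho_\hbar$ is an algebra morphism, and it reduces to $\rho$ modulo $\hbar$. Projecting (10) gives
$$m\circ\Big(a(u)\otimes1+1\otimes a(u)+\sum a(u_{(1)})\otimes a(u_{(2)})\Big)=a(u)\circ m.$$
Adding $\varepsilon(u)m$ to both sides yields the first identity in (1).

**The unit.** A formal deformation of a unital algebra has a unit $e\in1+\hbar\mathcal O[[\hbar]]$. Conjugating $m$ and $\rho_\hbar$ by pointwise multiplication by $e$, we may assume $e=1$. Call the resulting product $\star$. Write the action as $\triangleright$ and the antipode as $\mathsf S$. Then
$$u\triangleright1=\sum(u_{(1)}\triangleright1)\star\big(u_{(2)}\mathsf S(u_{(3)})\triangleright1\big)=\sum u_{(1)}\triangleright\big(1\star(\mathsf S(u_{(2)})\triangleright1)\big)=\varepsilon(u).$$

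Finally, if $k\in K$ and $\gamma(k)=0$, then $k$ fixes $p$, and $\operatorname{Ad}_k$ preserves $\delta$. Since $F$ is $K$-equivariant, every construction in this section commutes with $k$. This proves Theorem D. ∎

## 6. Proofs of Theorems A, B and C

### Proof of Theorem A

First suppose that $K$ acts properly. Then it preserves a Riemannian metric, which gives (i). There is also a cutoff function $\chi$ on $M$ with $\int_K(k\cdot\chi)\,dk=1$ for a left Haar measure. For an element $v$ of a finite-dimensional $K$-module $E$, the integral
$$\int_K(k\cdot\chi)\otimes(k\cdot v)\,dk$$
is an invariant element of $\mathcal O\otimes E$. Applied to a linear projection $\mathfrak g\to\mathfrak k$, this gives an invariant projection $\mathcal O\otimes\mathfrak g\to\mathcal O\otimes\mathfrak k$. Applied to $p\in A^1$, it gives an invariant element $p-r$. So (ii) holds.

For $K=G$, condition (iii) and the first part of (ii) are trivial. Taking $K=G$ therefore proves case 1. It also proves case 2, with $r$ constant.

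In case 3, take a maximal compact subgroup $K$. It acts properly, and the van Est isomorphism $H^2(G,\mathcal O)\cong H^2(\mathfrak g,K;\mathcal O)$ gives (iii).

In case 4, $H^1(G,E)=0$ for every rational module $E$. Hence $G$ is coboundary. The connections on the affine variety $M$ form a nonempty affine space over a rational module, so one of them is invariant. Theorem D applies with $K=G$.

The last assertion is Theorem D with $K=\{1\}$. ∎

### Proof of Theorem B

Take $K=G$. An $H$-invariant complement to $\mathfrak h$ defines an invariant connection on $H\backslash G$. This settles the coboundary case.

If $H$ is compact or reductive, such a complement exists. By complete reducibility, $H$ also fixes a point of the affine space $p+\Lambda^2\mathfrak g$. Evaluation at the base point identifies $(\mathcal O\otimes A^1)^G$ with $(A^1)^H$. So this fixed point gives a $G$-invariant element $p-r$ of $\mathcal O\otimes A^1$. Thus (ii) holds, and Theorem D applies. ∎

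### Proof of Theorem C

Take $\mathbb F=\mathbb C$, and let $\mathfrak s$ be the semisimple part of $\mathfrak g_{\mathbb C}$. The central part of $t$ affects neither $\Phi$ nor $[t_{12},t_{23}]$, so we may assume $t\in S^2\mathfrak s$.

Choose a solution $r_0+t/2$ of the classical Yang–Baxter equation with $r_0\in\Lambda^2\mathfrak s$, for example a multiple of the standard one on each simple factor. Then
$$\operatorname{CYB}(r_0)=\tfrac14[t_{12},t_{23}].$$
The bracket of $\rho(r_0)$ has Jacobiator $-\rho(\operatorname{CYB}(r_0))$. The quasi-Poisson bivector $\pi$ is invariant, so $[\pi,\rho(r_0)]=0$. Hence $\pi+\rho(r_0)$ is a Poisson structure, and the action is Poisson for $\gamma(g)=\operatorname{Ad}_gr_0-r_0$.

Apply Theorem D with $K=G$, and restrict the action to $U_\hbar(\mathfrak s)$. The cocycle $\gamma$ vanishes on the centre $Z(G)$. So $Z(G)$ preserves $\star$ and commutes with $\rho_\hbar$.

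By [EK1, §6], there is an isomorphism, equal to the identity modulo $\hbar$, from $U_\hbar(\mathfrak s)$ to $U(\mathfrak s)[[\hbar]]$ with coproduct $J^{-1}\Delta_0J$. Here $\Delta_0$ is the usual coproduct, and
$$J=1+\tfrac\hbar2(r_0+t/2)+O(\hbar^2),\qquad\Phi\,J^{12,3}J^{1,2}=J^{1,23}J^{2,3}.$$
Thus $\rho_\hbar$ becomes a formal deformation of the Lie algebra morphism $\rho:\mathfrak s\to\operatorname{Diff}(M)^{Z(G)}$.

We have $H^1(\mathfrak s,\operatorname{Diff}(M)^{Z(G)})=0$. Indeed, a cocycle takes values in operators of bounded order. It integrates to the simply connected cover of $[G,G]$, which is compact, and averaging shows that it is a coboundary. Conjugating order by order by an element of $1+\hbar\operatorname{Diff}(M)^{Z(G)}[[\hbar]]$, we may therefore assume that $U(\mathfrak s)$ acts by $\rho$. This does not change the commutator of $\star$ to first order.

Put $m=\star\circ J^{-1}$. By (1), $m$ is $\mathfrak s$-invariant. It is also $Z(G)$-invariant, and hence $G$-invariant. Associativity of $\star$ and the equation for $J$ give $m(m\otimes1)=m(1\otimes m)\Phi$. To first order, the commutator of $m$ is the bracket of $(\pi+\rho(r_0))-\rho(r_0)=\pi$. ∎

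## References

- [AM] Y. Ait Mohamed, M. Mayrand, *Integration and quantization of 1-shifted coisotropics*, arXiv:2610.10151.
- [AKM] A. Alekseev, Y. Kosmann-Schwarzbach, E. Meinrenken, *Quasi-Poisson manifolds*, Canad. J. Math. 54 (2002).
- [CV] D. Calaque, M. Van den Bergh, *Global formality at the $G_\infty$-level*, Mosc. Math. J. 10 (2010); arXiv:0710.4510.
- [Do] V. Dolgushev, *Covariant and equivariant formality theorems*, Adv. Math. 191 (2005); arXiv:math/0307212.
- [Dr] V. Drinfeld, *On Poisson homogeneous spaces of Poisson–Lie groups*, Theoret. and Math. Phys. 95 (1993).
- [EE1] B. Enriquez, P. Etingof, *Quantization of Alekseev–Meinrenken dynamical r-matrices*, Amer. Math. Soc. Transl. Ser. 2, 210 (2003).
- [EE2] B. Enriquez, P. Etingof, *On the invertibility of quantization functors*, J. Algebra 289 (2005); arXiv:math/0306212.
- [EE3] B. Enriquez, P. Etingof, *Quantization of classical dynamical r-matrices with nonabelian base*, Comm. Math. Phys. 254 (2005); arXiv:math/0311224.
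- [EdK] C. Esposito, N. de Kleijn, *Universal deformation formula, formality and actions*, arXiv:1704.07054.
- [ENST] C. Esposito, R. Nest, J. Schnitzer, B. Tsygan, *Quantization of the momentum map via $\mathfrak g$-adapted formalities*, arXiv:2502.18295.
- [EK1] P. Etingof, D. Kazhdan, *Quantization of Lie bialgebras, I*, Selecta Math. 2 (1996).
- [EK2] P. Etingof, D. Kazhdan, *Quantization of Lie bialgebras, II*, Selecta Math. 4 (1998); arXiv:q-alg/9701038.
- [EK3] P. Etingof, D. Kazhdan, *Quantization of Poisson algebraic groups and Poisson homogeneous spaces*, in Symétries quantiques (Les Houches, 1995).
- [GH] G. Ginot, G. Halbout, *A formality theorem for Poisson manifolds*, with an appendix by B. Enriquez and P. Etingof, Lett. Math. Phys. 66 (2003).
- [Ha1] G. Halbout, *Globalization of Tamarkin's formality theorem*, Lett. Math. Phys. 71 (2005).
- [Ha2] G. Halbout, *Formality theorem for Lie bialgebras and quantization of twists and coboundary r-matrices*, Adv. Math. 207 (2006); arXiv:math/0506487.
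- [Ha3] G. Halbout, *Quantization of r–Z-quasi-Poisson manifolds and related modified classical dynamical r-matrices*, arXiv:0801.2789.
- [Hi] V. Hinich, *Tamarkin's proof of Kontsevich formality theorem*, Forum Math. 15 (2003); arXiv:math/0003052.
- [KMST] E. Karolinsky, K. Muzykin, A. Stolin, V. Tarasov, *Dynamical Yang–Baxter equations, quasi-Poisson homogeneous spaces, and quantization*, arXiv:math/0309203.
- [Ko] M. Kontsevich, *Deformation quantization of Poisson manifolds*, Lett. Math. Phys. 66 (2003).
- [LS] D. Li-Bland, P. Ševera, *Coherent quantization using coloured surfaces*, arXiv:1510.05615.
- [LV] J.-L. Loday, B. Vallette, *Algebraic Operads*, Springer, 2012.
- [Lu] J.-H. Lu, *Poisson homogeneous spaces and Lie algebroids associated to Poisson actions*, Duke Math. J. 86 (1997).
- [Me] E. Meinrenken, *Dirac actions and Lu's Lie algebroid*, Transform. Groups 22 (2017).
- [Pr] J. P. Pridham, *Quantisation of derived Poisson structures*, arXiv:1708.00496.
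- [Sa] P. Safronov, *Poisson–Lie structures as shifted Poisson structures*, Adv. Math. 381 (2021); arXiv:1706.02623.
- [Ta] D. Tamarkin, *Another proof of M. Kontsevich formality theorem*, arXiv:math/9803025.
- [TT] D. Tamarkin, B. Tsygan, *Noncommutative differential calculus, homotopy BV algebras and formality conjectures*, arXiv:math/0002116.
- [Tg] X. Tang, *A counter example of invariant deformation quantization*, Travaux Mathématiques 16 (2005).
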